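\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\section{#1}\setcounter{equation}{0}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Co}{\mathbb C}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\title{K\"AHLER GROUPS ARE PROJECTIVE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We consider a compact K\"ahler manifold fibred over a projective manifold in such a way that the fundamental group of a smooth fibre has virtually abelian image. We show that its fundamental group is that of a finite covering of an abelian scheme over a projective surface. No linearity or residual finiteness is assumed. Combining this with the recent proof of Campana's abelianity conjecture, we solve the Kodaira problem for fundamental groups: every K\"ahler group is the fundamental group of a smooth complex projective surface.
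\end{abstract}

\sect{Introduction.}
{\bf 1.1.} A group is called {\em K\"ahler} (respectively, {\em projective}) if it is the fundamental group of a compact K\"ahler (respectively, complex projective) manifold. All manifolds are assumed connected. Our aim is to show that these two classes of groups coincide. The main step is a structure theorem for fibred K\"ahler manifolds, for which we need the following notation.

Let $f:M\longrightarrow B$ be a surjective holomorphic map with connected fibres from a compact K\"ahler manifold to a projective manifold. We write $\Gamma:=\pi_1(M)$ and denote by $N\subset\Gamma$ the image of the fundamental group of a smooth fibre. It is a finitely generated normal subgroup. If $N$ is virtually abelian, it has a characteristic free abelian subgroup $\Lambda$ of finite index, and $\Lambda$ is then normal in $\Gamma$.

\begin{Th}\label{te1}
Assume that $N$ is virtually abelian, and let $\Lambda\subset N$ be a free abelian subgroup of finite index which is normal in $\Gamma$. Put $Q:=\Gamma/\Lambda$. Then there are a smooth projective surface $Y$ and an abelian scheme ${\cal A}\longrightarrow Y$ such that
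$$
\pi_1(Y)\cong Q,\qquad \pi_1({\cal A})\cong\Lambda\rtimes Q,
$$
and $\Gamma$ is isomorphic to a subgroup of finite index in $\pi_1({\cal A})$. In particular, $\Gamma$ is projective.
\end{Th}
\begin{Rem}
{\rm Nothing is assumed about the singular fibres of $f$, and $\Gamma$ may fail to be residually finite. The conclusion concerns $\Gamma$ itself, and not merely one of its subgroups of finite index.}
\end{Rem}
\begin{Ex}
{\rm A primary Kodaira surface is a bundle of elliptic curves over an elliptic curve. Its first Betti number is $3$, so its fundamental group is not projective. Thus it is not enough in Theorem \ref{te1} that the base and the fibres be K\"ahler.}
\end{Ex}
{\bf 1.2.} Whether every K\"ahler group is projective is an old question, see [JR], [ABCKT]. It is often called the Kodaira problem for fundamental groups. The answer is positive for K\"ahler surfaces, since Kodaira showed that they deform to projective ones. This approach fails in general: Voisin [V] constructed compact K\"ahler manifolds which do not have the homotopy type of a projective manifold.

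Baues and Riesterer [BR] settled the case of virtually abelian groups. Campana, Claudon and Eyssidieux [CCE1], [CCE2] proved that a linear K\"ahler group has a projective subgroup of finite index, and Claudon [Cl] showed that the group itself is projective. Claudon, H\"oring and Lin [CHL] treated the fundamental groups of all K\"ahler threefolds. To our knowledge the question has remained open for non-linear groups in dimension at least four. Non-linear K\"ahler groups do exist, by Toledo [T].

Recall that a compact K\"ahler manifold $F$ is {\em special} if, for each $p\geq1$, no rank one coherent subsheaf of $\Omega_F^p$ has Kodaira--Iitaka dimension $p$. We use two results about such manifolds. The second one is Campana's abelianity conjecture, proved in a preprint of September 2026.

\medskip\noindent
{\bf Theorem ([Ca, Th.\,2.39]).} {\em The very general fibre of the algebraic reduction of a compact K\"ahler manifold is special.}

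\medskip\noindent
{\bf Theorem ([O]).} {\em The fundamental group of a special compact K\"ahler manifold is virtually abelian.}

\medskip
Together with Theorem \ref{te1} they give the full answer.
\begin{Th}\label{te2}
Every K\"ahler group is the fundamental group of a smooth complex projective surface.
\end{Th}
\begin{Rem}\label{dep}
{\rm The preprint [O] is used once, in Section 5, and the proof of Theorem \ref{te1} is independent of it. In dimension at most three the abelianity conjecture is an earlier theorem of Campana and Claudon [CC]. So [O] is not needed when the algebraic dimension of $M$ is at least $\dim_{\Co}M-3$. This covers, for instance, all K\"ahler fourfolds with a non-constant meromorphic function.}
\end{Rem}
{\bf 1.3.} Here are two consequences for the class of K\"ahler groups.
\begin{Cor}\label{nf}
Every K\"ahler group is the fundamental group of a smooth projective surface defined over a number field. In particular, its profinite completion is the geometric \'etale fundamental group of such a surface.
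\end{Cor}
\begin{Cor}\label{fin}
Let $K$ be a finite normal subgroup of a group $G$. If $G/K$ is K\"ahler, then $G$ is K\"ahler.
\end{Cor}
{\bf 1.4.} Our use of twisted harmonic forms draws on Brudnyi's paper [Br], where triangular representations of K\"ahler groups are factored through the Albanese map of a finite covering. In [Br, Sec.\,3] he considers a lattice carried by the fibres of a map onto a curve. He splits the corresponding group extension after enlarging the coefficients, and so obtains an affine representation. He then represents it by a twisted harmonic 1-form and restricts this form to the fibres. Our proof has three similar steps, over a base of any dimension and for an arbitrary action on the lattice. They show that $\Lambda$ is the lattice of a quotient of the Albanese torus of a finite covering of the fibre.

That the abelianity conjecture should reduce K\"ahler groups to torus fibrations over an algebraic base is part of Campana's programme [Ca]. The passage from a smooth family of tori to an algebraic one is the strategy of [CCE2], [Cl]. In those papers the smooth family lives on a finite covering supplied by Selberg's lemma, which is unavailable here. We work instead on the covering with group $Q$, which is usually infinite, and replace the base by a space with a proper action of $Q$. This action is made free by a variant of the Godeaux--Serre construction [Se]. Related constructions for Deligne--Mumford stacks appear in [KV] and [S2].

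Section 2 contains three lemmas on harmonic forms and families of tori. Proper actions are treated in Section 3, and Theorem \ref{te1} is proved in Section 4.

\sect{Harmonic Forms and Families of Tori.}
{\bf 2.1.} Let $M$ be a compact K\"ahler manifold and $V$ a finite-dimensional semisimple complex representation of $\pi_1(M)$. We use the same letter for the associated flat bundle and denote its connection by $D$. Given a Hermitian metric $h$ on $V$, write
$$
D=\partial+\overline\partial+\theta+\overline\theta ,
$$
where $\partial+\overline\partial$ is unitary, $\theta$ is an $End(V)$-valued $(1,0)$-form and $\overline\theta$ is its adjoint. By Corlette [Co] and Simpson [S1, Sec.\,1,2], one can choose $h$ so that the following holds.

{\bf (A)} {\em The equivariant map defined by $h$, from the universal covering of $M$ to the symmetric space of Hermitian metrics on $V$, is pluriharmonic.}

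{\bf (B)} {\em Every class in $H^1(M,V)$ is represented by a 1-form $a$ with}
$$
(\partial+\overline\theta)a=0,\qquad(\overline\partial+\theta)a=0 .
$$

\begin{Lm}\label{harm}
Let $\widehat M\longrightarrow M$ be a covering on which $V$ is trivial, and let $F\subset\widehat M$ be a compact complex submanifold. Denote by $W_F$ the image of $H^1(\widehat M,\Co)$ in $H^1(F,\Co)$. Let $\sigma\in H^1(M,V)$ and $l\in V^*$, so that $l(\sigma)\in H^1(\widehat M,\Co)$. Then both Hodge components of $l(\sigma)|_F$ belong to $W_F$.
\end{Lm}
{\bf Proof.} Represent $\sigma$ by a form $a$ as in (B), and let $a=a'+a''$ be its decomposition into types $(1,0)$ and $(0,1)$. Separating types in (B) we get
$$
\partial a'=\theta a'=0,\qquad\overline\partial a''=\overline\theta a''=0,\qquad
\partial a''+\overline\theta a'=0,\qquad\overline\partial a'+\theta a''=0 .
$$
Put $b:=a'-a''$ and $D^\vee:=\partial+\overline\partial-\theta-\overline\theta$. These identities give $D^\vee b=0$. Indeed, the components of types $(2,0)$ and $(0,2)$ vanish term by term, and the component of type $(1,1)$ is
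$$
(\overline\partial a'+\theta a'')-(\partial a''+\overline\theta a')=0 .
$$
Since $dh(u,v)=h(Du,v)+h(u,D^\vee v)$, the scalar 1-form $h(u,b)$ on $\widehat M$ is closed for every flat section $u$.

By (A), the metric $h$ defines a harmonic map from the compact manifold $F$ to a simply connected space of non-positive curvature. Such a map is constant. Choose a flat frame $e_1,\dots,e_r$ on $\widehat M$ which is orthonormal along $F$, and write $a=\sum a_je_j$. The forms $a_j$ and $\overline{h(e_j,b)}$ are closed on $\widehat M$. Their restrictions to $F$ are $a_j'+a_j''$ and $a_j'-a_j''$. Hence $a_j'|_F$ and $a_j''|_F$ are closed and their classes lie in $W_F$. Being closed and of pure type, they represent the Hodge components of $[a_j]|_F$. It remains to note that $l(\sigma)$ is a linear combination of the $[a_j]$.\ \ \ \ $\Box$

\medskip\noindent
{\bf 2.2.} Let $W$ be a real vector space with a symplectic form $\psi$. The Siegel space ${\cal S}(W,\psi)$ consists of the Lagrangian subspaces $L\subset W\otimes\Co$ such that $i\psi(v,\overline v)>0$ for all non-zero $v\in L$. It is biholomorphic to the domain of complex symmetric matrices of operator norm less than $1$.

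\begin{Lm}\label{abel}
Let $Y$ be a projective manifold with fundamental group $Q$ and universal covering $\widetilde Y$. Let $Q$ act on a lattice $\Lambda$, and let $\psi$ be a $Q$-invariant real symplectic form on $W:=Hom(\Lambda,\R)$. If there is a $Q$-equivariant holomorphic map $\widetilde Y\longrightarrow{\cal S}(W,\psi)$, then there is an abelian scheme ${\cal A}\longrightarrow Y$ with $\pi_1({\cal A})\cong\Lambda\rtimes Q$.
\end{Lm}
{\bf Proof.} The space of $Q$-invariant alternating forms on $W$ is defined by linear equations with rational coefficients. So it contains rational forms $\psi_1$ arbitrarily close to $\psi$. Write $\psi_1(x,y)=\psi(Ax,y)$. The operator $A$ is close to the identity, commutes with $Q$ and satisfies $\psi(Ax,y)=\psi(x,Ay)$. Its square root $S$, defined by the binomial series in $A-1$, has the same three properties. Therefore
$$
\psi_1(x,y)=\psi(Sx,Sy),
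$$
and $L\mapsto S^{-1}L$ is a $Q$-equivariant biholomorphism of ${\cal S}(W,\psi)$ onto ${\cal S}(W,\psi_1)$.

Composing with the given map, we obtain on $Y$ a variation of Hodge structure of types $(1,0),(0,1)$ with lattice $Hom(\Lambda,\Z)$. It is polarized by an integral multiple of $\psi_1$. By [D1, 4.4.3] it is the first cohomology of a polarized abelian scheme ${\cal A}\longrightarrow Y$. Topologically ${\cal A}$ is the quotient of $\widetilde Y\times(\Lambda\otimes\R)$ by $\Lambda\rtimes Q$, which gives its fundamental group.\ \ \ \ $\Box$

\medskip\noindent
{\bf 2.3.} The next lemma splits an extension up to finite index. It rests on the injectivity of pullback by a surjective map from a compact K\"ahler manifold, cf. [We].

\begin{Lm}\label{split}
Let $\{e\}\to\Lambda\to\Gamma\to Q\to\{e\}$ be an extension with $\Lambda$ a lattice and $Q=\pi_1(Y)$, where $Y$ is a smooth projective surface. Suppose that $p:Z\longrightarrow Y$ is a surjective holomorphic map from a compact K\"ahler manifold and that $p_*:\pi_1(Z)\longrightarrow Q$ lifts to $\Gamma$. Then there are an integer $k\geq1$ and a crossed homomorphism $\sigma:\Gamma\longrightarrow\Lambda$ with $\sigma|_\Lambda=k\cdot id$. Moreover, $\Gamma$ embeds in $\Lambda\rtimes Q$ as a subgroup of finite index.
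\end{Lm}
{\bf Proof.} Let $c\in H^2(Q,\Lambda)$ be the class of the extension. The natural map $H^2(Q,\Lambda)\longrightarrow H^2(Y,\Lambda)$ is injective, since the universal covering of $Y$ has no first cohomology. Let $\alpha$ be the image of $c$ in $H^2(Y,\Lambda\otimes\R)$. The lifting assumption gives $p^*\alpha=0$.

Let $\omega$ be a K\"ahler form on $Z$, let $m:=\dim_{\Co}Z-2$, and let $v>0$ be the integral of $\omega^m$ over a general fibre of $p$. For any $\beta\in H^2(Y,Hom(\Lambda,\R))$ we have
$$
v\int_Y\langle\alpha\cup\beta\rangle=\int_Z\langle p^*\alpha\cup p^*\beta\rangle\cup[\omega]^m=0 .
$$
By Poincar\'e duality $\alpha=0$. As $Y$ is a finite complex, the kernel of $H^2(Y,\Lambda)\longrightarrow H^2(Y,\Lambda\otimes\R)$ is torsion. So $kc=0$ for some $k\geq1$.

In the exact sequence
$$
H^1(\Gamma,\Lambda)\longrightarrow Hom_Q(\Lambda,\Lambda)\longrightarrow H^2(Q,\Lambda)
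$$
the identity of $\Lambda$ goes to $\pm c$. Hence $k\cdot id$ extends to a crossed homomorphism $\sigma$. The homomorphism $\gamma\mapsto(\sigma(\gamma),\gamma\Lambda)$ from $\Gamma$ to $\Lambda\rtimes Q$ is multiplication by $k$ on $\Lambda$ and induces the identity of $Q$. It is therefore injective, with image of finite index.\ \ \ \ $\Box$

\sect{Proper Actions with Projective Quotient.}
{\bf 3.1.} Call a group {\em poly-free} if it is obtained from the trivial group by finitely many extensions with finitely generated free quotients. By Artin's theorem [SGA4, XI, 3.3], every smooth complex variety contains a dense Zariski open set $U$ which is an iterated fibre bundle with affine curves as fibres. Such a $U$ is aspherical and $\pi_1(U)$ is poly-free. We call it an {\em Artin neighbourhood}. The following fact is standard.

\begin{Lm}\label{poly}
Let $K$ be a finite normal subgroup of a group $E$ with $E/K$ poly-free. Then $E$ has a normal subgroup $E_0$ of finite index such that $E_0\cap K=\{e\}$.
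\end{Lm}
{\bf Proof.} We use induction on the number of extensions. If $E=K$, take $E_0=\{e\}$. Otherwise there is a normal subgroup $E_1\supset K$ such that $E/E_1$ is free and $E_1/K$ is poly-free of smaller length. By induction $E_1$ has a subgroup $E_2$ of finite index meeting $K$ trivially. Since $E_1$ is finitely generated, we may shrink $E_2$ so that it is characteristic in $E_1$.

The group $E/E_2$ is an extension of a free group by the finite group $E_1/E_2$, so it splits. The preimage in $E$ of a complement has finite index and meets $E_1$ in $E_2$. Its normal core is the required subgroup.\ \ \ \ $\Box$

\medskip\noindent
{\bf 3.2.} By a {\em resolution} of a normal complex space we mean a proper bimeromorphic holomorphic map onto it from a manifold. The action in the next statement is not assumed to be effective.

\begin{Proposition}\label{model}
Let a group $Q$ act holomorphically and properly discontinuously on a connected normal complex space $\widehat B$. Assume that $B:=\widehat B/Q$ is projective and that every resolution of $\widehat B$ is simply connected. Then there is a smooth projective surface $Y$ with $\pi_1(Y)\cong Q$ whose universal covering admits a $Q$-equivariant holomorphic map to $\widehat B$.
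\end{Proposition}
{\bf Proof.} Let $K$ be the kernel of the action. It is a finite group. We need the following lemma.

\begin{Lm}\label{bundle}
There are a $Q$-equivariant resolution $\widehat B_1\longrightarrow\widehat B$, which carries a $Q$-equivariant relatively ample line bundle, and a non-zero $Q$-equivariant holomorphic vector bundle ${\cal F}$ on $\widehat B_1$ such that $K$ acts faithfully on every fibre of ${\cal F}$.
\end{Lm}
We derive the proposition from the lemma and prove the lemma afterwards. Put
$$
{\cal G}:={\cal O}\oplus{\cal F}\oplus T\widehat B_1,\qquad\widehat P:={\mathbb P}({\cal G}\oplus{\cal G}\oplus{\cal G}),
$$
the bundle of lines over $\widehat B_1$. The manifold $\widehat P$ is simply connected because $\widehat B_1$ is. The group $Q$ acts on it properly discontinuously with compact quotient $P$.

Suppose that $q\in Q$, $q\neq e$, fixes a point $y\in\widehat B_1$. Then $q$ has finite order. If it acts trivially on $T_y\widehat B_1$, it acts trivially near $y$ and hence on all of $\widehat B_1$. In that case $q\in K$, so it acts non-trivially on ${\cal F}_y$. Thus $q$ always has at least two distinct eigenvalues on ${\cal G}_y$, one of them equal to $1$. Each eigenspace of $q$ in ${\cal G}_y^{\oplus3}$ therefore has codimension at least $3$.

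It follows that the points of $\widehat P$ with non-trivial stabilizer form an analytic subset of codimension at least $3$. Its complement $\widehat P^\circ$ is simply connected. So $P^\circ:=\widehat P^\circ/Q$ is a manifold with fundamental group $Q$.

Next we check that the normal space $P$ is projective. By Lemma \ref{bundle} and the compactness of $B$, there is a $Q$-equivariant line bundle on $\widehat P$ which is ample on the fibres of $\widehat P\longrightarrow\widehat B$. The stabilizers have bounded order, so a power of this bundle descends to $P$. The fibres of $P\longrightarrow B$ are finite quotients of the fibres of $\widehat P\longrightarrow\widehat B$. Hence the descended bundle is relatively ample over the projective variety $B$, and $P$ is projective.

Embed $P$ in a projective space and let $Y$ be its intersection with a general linear subspace of codimension $\dim P-2$. Since $P\setminus P^\circ$ has codimension at least $3$, the surface $Y$ lies in $P^\circ$. It is smooth by Bertini's theorem. The Lefschetz theorem for smooth quasi-projective varieties [GM, Part II, 1.2 and 5.1] says that the pair $(P^\circ,Y)$ is 2-connected. Hence $\pi_1(Y)\cong Q$. The universal covering of $Y$ is its preimage in $\widehat P$, and this preimage maps equivariantly to $\widehat B$.

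So the proposition is reduced to Lemma \ref{bundle}.

\medskip\noindent
{\bf Proof of Lemma \ref{bundle}.} The group $Q/K$ acts freely outside a nowhere dense analytic subset of $\widehat B$, whose image in $B$ is algebraic. Choose an Artin neighbourhood $U$ in the smooth part of $B$ which avoids this image. Its preimage $\widehat U\subset\widehat B$ is a connected Galois covering of $U$ with group $Q/K$. Consider the fibre product
$$
E:=\pi_1(U)\times_{Q/K}Q .
$$
The kernel of $E\longrightarrow\pi_1(U)$ is $K$. The kernel $R$ of $E\longrightarrow Q$ is identified with $\pi_1(\widehat U)$.

Let $E_0$ be given by Lemma \ref{poly}. The group $E$ acts on the universal covering $\widetilde U$ through $\pi_1(U)$, and on the finite set $E/E_0$ by left multiplication. Put
$$
T^\circ:=(\widetilde U\times E/E_0)/R .
$$
This is a finite unbranched covering of $\widehat U=\widetilde U/R$, possibly disconnected, with a compatible action of $Q=E/R$. As $K\cap E_0=\{e\}$, the group $K$ acts freely on each of its fibres.

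By the Grauert--Remmert theorem [SGA1, XII, 5.4], $T^\circ$ extends uniquely to a finite branched covering $\nu:T\longrightarrow\widehat B$ with $T$ normal. By uniqueness the action of $Q$ extends to $T$. Thus ${\cal E}:=\nu_*{\cal O}_T$ is a $Q$-equivariant coherent sheaf. Over $\widehat U$ it is locally free of rank $r:=|E/E_0|$, and $K$ acts faithfully on its fibres there.

The relative Grassmannian of locally free rank $r$ quotients of ${\cal E}$ is projective over $\widehat B$ and is an isomorphism over $\widehat U$. Let $\widehat B_0$ be the closure of $\widehat U$ in it. The tautological quotient is a $Q$-equivariant vector bundle on $\widehat B_0$ with relatively ample determinant.

Let $\widehat B_1\longrightarrow\widehat B_0$ be the canonical resolution of [BM], [W]. It commutes with local isomorphisms and does not change the smooth locus. Since $\widehat B_0/Q$ is compact, it is a finite composition of blow-ups with $Q$-invariant centres. A suitable combination of the exceptional divisors and of the above determinant is a $Q$-equivariant line bundle which is ample relative to $\widehat B$.

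Let ${\cal F}$ be the pullback to $\widehat B_1$ of the tautological quotient. The group $K$ acts trivially on $\widehat B_1$, and the character of its representation on ${\cal F}_y$ is locally constant in $y$. This representation is faithful for $y\in\widehat U$, hence for all $y$.\ \ \ \ $\Box$

\sect{Proof of Theorem \ref{te1}.}
{\bf 4.1.} Choose an Artin neighbourhood $U\subset B$ over which $f$ is a submersion. After blowing up $B$ outside $U$ and $M$ outside $M_U:=f^{-1}(U)$, we may assume that $B\setminus U$ is a divisor with simple normal crossings. The new $M$ is still K\"ahler, and $\Gamma$ and $N$ are unchanged.

Let $F$ be a fibre over a point of $U$. Since $U$ is aspherical, there is an exact sequence
\begin{equation}\label{seq}
\{e\}\longrightarrow\pi_1(F)\longrightarrow\pi_1(M_U)\longrightarrow\pi_1(U)\longrightarrow\{e\}.
\end{equation}
Recall also that $\pi_1(M_U)$ surjects onto $\Gamma$.

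Let $\widehat M\longrightarrow M$ be the Galois covering with group $Q$, so that $\pi_1(\widehat M)=\Lambda$. Let $F'$ be a connected component of the preimage of $F$. It is a finite covering of $F$ with group $N/\Lambda$. Its fundamental group is the kernel of $\pi_1(F)\longrightarrow Q$, and
\begin{equation}\label{onto}
\pi_1(F')\longrightarrow\pi_1(\widehat M)=\Lambda\ \ \mbox{is surjective.}
\end{equation}

\begin{Lm}\label{stein}
There is a proper surjective $Q$-equivariant holomorphic map $g:\widehat M\longrightarrow\widehat B$ with connected fibres onto a normal space with the following properties.

(1) $Q$ acts properly discontinuously on $\widehat B$, and $\widehat B/Q=B$.

(2) The preimage $\widehat U\subset\widehat B$ of $U$ is an unbranched covering of $U$. Over $\widehat U$ the map $g$ is a submersion, and $F'$ is one of its fibres.

(3) Every resolution of $\widehat B$ is simply connected.
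\end{Lm}
{\bf Proof.} Every point of $B$ has a polydisc neighbourhood $\Delta$ with $\Delta\setminus U=\{z_1\cdots z_s=0\}$ for some $s\geq0$. Let $\Gamma_\Delta\subset\Gamma$ be the image of the fundamental group of the manifold $M_\Delta:=f^{-1}(\Delta)$. Loops in $M_\Delta$ can be moved into $M_U$. Hence $\Gamma_\Delta/N$ is a quotient of $\pi_1(\Delta\cap U)=\Z^s$.

For each $j\leq s$ choose a prime divisor in $M_\Delta$ which maps onto $\{z_j=0\}$. Let $m_j\geq1$ be the order of $z_j\circ f$ along it. A small loop around a general point of this divisor is contractible in $M_\Delta$, and it projects to $m_j$ times the $j$-th generator of $\Z^s$. Thus $\Gamma_\Delta/N$ is finite, and so is $\Gamma_\Delta/\Lambda$.

Consequently each connected component of the preimage of $M_\Delta$ in $\widehat M$ is a finite covering of $M_\Delta$. In particular, it is proper over $\Delta$. The Stein factorizations of these components glue to a map $g:\widehat M\longrightarrow\widehat B$, where the points of $\widehat B$ are the connected components of the fibres of $\widehat M\longrightarrow B$. The group $Q$ permutes the components over $\Delta$ transitively with finite stabilizers, and the fibres of $f$ are connected. This gives (1). Statement (2) follows because $f$ is a fibre bundle over $U$.

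Let $\widehat B_1\longrightarrow\widehat B$ be a resolution. The map $g$ lifts to a meromorphic map from $\widehat M$ to $\widehat B_1$. This lift is holomorphic outside an analytic subset of codimension at least $2$, whose removal does not change $\pi_1(\widehat M)$. So it induces a homomorphism $\Lambda\longrightarrow\pi_1(\widehat B_1)$.

Over the complement of a nowhere dense analytic subset of $\widehat B_1$, the lift is a fibre bundle with connected fibres. Therefore this homomorphism is surjective. On the other hand, by (\ref{onto}) the group $\Lambda$ is generated by loops in a general fibre, so the homomorphism is trivial. This proves (3).\ \ \ \ $\Box$

\medskip\noindent
{\bf 4.2.} By Lemma \ref{stein} and Proposition \ref{model}, there is a smooth projective surface $Y$ with $\pi_1(Y)=Q$ and a $Q$-equivariant holomorphic map $\widetilde Y\longrightarrow\widehat B$. If $\Lambda=0$, we take ${\cal A}=Y$ and the proof is finished. From now on we assume that $\Lambda\neq0$. Then $d:=\dim_{\Co}F\geq1$.

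The quotient $(\widehat M\times\widetilde Y)/Q$ by the diagonal action is a covering of $M\times Y$, so it is a K\"ahler manifold. It contains the closed analytic subset
$$
Z_0:=(\widehat M\times_{\widehat B}\widetilde Y)/Q .
$$
Since $g$ is proper and surjective, so is $Z_0\longrightarrow Y$. In particular, $Z_0$ is compact. Choose an irreducible component of $Z_0$ which maps onto $Y$, and resolve its singularities by blow-ups. We get a compact K\"ahler manifold $Z$ with a map to $M$ and a surjective map to $Y$.

By construction, the coverings $\widehat M\longrightarrow M$ and $\widetilde Y\longrightarrow Y$ pull back to the same principal $Q$-bundle on $Z$. Thus $\pi_1(Z)\longrightarrow Q$ lifts to $\Gamma$. Lemma \ref{split} now gives a crossed homomorphism
\begin{equation}\label{sigma}
\sigma:\Gamma\longrightarrow\Lambda,\qquad\sigma|_\Lambda=k\cdot id,\quad k\geq1,
\end{equation}
and an embedding of $\Gamma$ in $\Lambda\rtimes Q$ with finite index. It remains to realize $\Lambda\rtimes Q$ by an abelian scheme over $Y$.

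\begin{Lm}\label{ss}
The representation of $\Gamma$ on $V:=\Lambda\otimes\Co$ given by conjugation is semisimple.
\end{Lm}
{\bf Proof.} The subgroup $\pi_1(F')$ is normal in $\pi_1(M_U)$, being the intersection of $\pi_1(F)$ with the kernel of the map to $Q$. By (\ref{seq}), the quotient $E:=\pi_1(M_U)/\pi_1(F')$ is an extension of $\pi_1(U)$ by a finite group. Take $E_0\subset E$ as in Lemma \ref{poly}.

Let $M_1\longrightarrow M_U$ and $U_1\longrightarrow U$ be the finite coverings corresponding to the preimage and to the image of $E_0$. Then $U_1$ is a smooth quasi-projective variety, and $M_1\longrightarrow U_1$ is a proper holomorphic submersion having $F'$ as a fibre. The first cohomology of its fibres is a variation of Hodge structure, with a real polarization given by the K\"ahler form of $M$.

The monodromy of a polarizable complex variation of Hodge structure on a smooth quasi-projective variety is semisimple [D2, 1.11--1.13]. Hence $H_1(F',\Co)$ is a semisimple module for the action of $\pi_1(M_1)$ by conjugation. By (\ref{onto}), $V$ is a quotient of this module. So $V$ is semisimple for a subgroup of finite index in $\Gamma$, and therefore for $\Gamma$.\ \ \ \ $\Box$

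\medskip\noindent
{\bf 4.3.} Put $W:=Hom(\Lambda,\R)=H^1(\widehat M,\R)$. For $y\in\widehat U$ write $F_y:=g^{-1}(y)$. By (\ref{onto}), restriction embeds $W$ in $H^1(F_y,\R)$.

\begin{Lm}\label{hodge}
For every $y\in\widehat U$, the subspace $W\subset H^1(F_y,\R)$ is a real sub-Hodge structure.
\end{Lm}
{\bf Proof.} We regard $\sigma$ as a class in $H^1(M,V)$. The representation $V$ is semisimple by Lemma \ref{ss}. It is trivial on $\widehat M$ because $\Lambda$ is abelian. For $l\in V^*$, formula (\ref{sigma}) shows that the class
$$
l(\sigma)\in H^1(\widehat M,\Co)=Hom(\Lambda,\Co)=V^*
$$
is equal to $kl$. So every element of $W\otimes\Co$ has the form $l(\sigma)$. By Lemma \ref{harm}, the Hodge components of its restriction to $F_y$ lie again in $W\otimes\Co$.\ \ \ \ $\Box$

\medskip
Let $\omega$ be the pullback to $\widehat M$ of a K\"ahler form on $M$. Define
$$
\psi(\alpha,\beta):=\int_{F_y}\alpha\wedge\beta\wedge\omega^{d-1},\qquad\alpha,\beta\in W .
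$$
The fibres $F_y$, $y\in\widehat U$, are homologous to each other and are permuted by $Q$. Hence $\psi$ is independent of $y$ and is $Q$-invariant. Put
$$
L_y:=(W\otimes\Co)\cap H^{1,0}(F_y).
$$
By Lemma \ref{hodge} we have $W\otimes\Co=L_y\oplus\overline{L_y}$. The form $\psi$ vanishes on $L_y$ for reasons of type, and $i\psi(\alpha,\overline\alpha)>0$ for every non-zero $\alpha\in L_y$. Thus $\psi$ is symplectic and $L_y\in{\cal S}(W,\psi)$.

The spaces $L_y$ are the intersections of a flat subbundle with the holomorphic subbundle $H^{1,0}$, and they have constant dimension. Therefore $y\mapsto L_y$ is a holomorphic map
$$
\Phi:\widehat U\longrightarrow{\cal S}(W,\psi).
$$
It is $Q$-equivariant, since $Q$ acts holomorphically on $\widehat M$.

We view $\Phi$ as a matrix function of operator norm less than $1$. As $\widehat B$ is normal, the Riemann extension theorem extends $\Phi$ to a holomorphic matrix function on $\widehat B$ with $\|\Phi\|\leq1$. The function $\|\Phi\|$ is plurisubharmonic and is less than $1$ on $\widehat U$. By the maximum principle it is less than $1$ everywhere. So $\Phi$ maps $\widehat B$ to ${\cal S}(W,\psi)$, and it is equivariant by continuity.

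We now apply Lemma \ref{abel} to the composition of $\widetilde Y\longrightarrow\widehat B$ with $\Phi$. It gives an abelian scheme ${\cal A}\longrightarrow Y$ with $\pi_1({\cal A})\cong\Lambda\rtimes Q$. By Section 4.2, $\Gamma$ is the fundamental group of a finite unbranched covering of the projective manifold ${\cal A}$. Such a covering is projective, and Theorem \ref{te1} follows.\ \ \ \ $\Box$

\sect{Proofs of Theorem \ref{te2} and Its Corollaries.}
{\bf Proof of Theorem \ref{te2}.} Let $M$ be a compact K\"ahler manifold. Blow-ups with smooth centres preserve the K\"ahler property and the fundamental group. So we may assume that the algebraic reduction of $M$ is a surjective holomorphic map $f:M\longrightarrow B$ with connected fibres onto a projective manifold, possibly a point.

By [Ca], some smooth fibre of $f$ is special. By [O], its fundamental group is virtually abelian, and hence so is $N$. Theorem \ref{te1} gives a projective manifold of dimension at least $2$ with fundamental group $\pi_1(M)$. By the Lefschetz theorem, a general two-dimensional linear section of it has the same fundamental group.\ \ \ \ $\Box$

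\medskip
If the fibres of $f$ have dimension at most $3$, then [CC] can replace [O] in this argument. This justifies Remark \ref{dep}.

\medskip\noindent
{\bf Proof of Corollary \ref{nf}.} The surface given by Theorem \ref{te2} is defined over a finitely generated $\overline{\mathbb Q}$-subalgebra of $\Co$. It is therefore a complex fibre of a smooth projective family over a smooth connected variety defined over $\overline{\mathbb Q}$. All complex fibres of this family are diffeomorphic. The fibre over any $\overline{\mathbb Q}$-point is the required surface. The second statement is the comparison theorem [SGA1, XII, 5.2].\ \ \ \ $\Box$

\medskip\noindent
{\bf Proof of Corollary \ref{fin}.} By Theorem \ref{te2}, $G/K=\pi_1(B)$ for a projective manifold $B$. The group $G$ acts through $G/K$ on the universal covering $\widehat B$ of $B$. The action is properly discontinuous because $K$ is finite. Every resolution of the simply connected manifold $\widehat B$ is simply connected. Proposition \ref{model} then shows that $G$ is projective, and in particular K\"ahler.\ \ \ \ $\Box$

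\end{document}
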